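\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Elastic surfaces in the critical dimension]{Shear invariance and the roughness of elastic surfaces in a random potential in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elastic surfaces of the critical dimension four, and of arbitrary codimension, in a Gaussian random potential at zero or positive temperature. Our first result concerns fractional Brownian potentials with Hurst index $H\in(0,1)$. We prove that the typical height in a box of side $L$ is of order $(\log L)^{1/(4-2H)}$, as the renormalization group predicts, and we find the order of the free energy fluctuations. For the Brownian potential, which models domain walls of the random-field Ising model, the height is of order $(\log L)^{1/3}$.

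Our second result concerns potentials with short-range correlations. In codimension one, we place the height between $(\log L)^{1/5}$ and $(\log L)^{1/4}$. The predicted exponent is $0.2083\ldots$, and the previous bounds were $(\log\log L)^{1/5}$ and $\log L$.

The proofs use the invariance of the potential under shears. Seen from the surface, the averaged Gibbs weight is log-concave jointly in the potential, the force, and the elastic matrix. This yields a Hilbert--Schmidt estimate on the covariance of the surface that controls all length scales at once.
\end{abstract}

\maketitle

\section{Introduction. Elastic surfaces in random potentials}

This paper is about one of the standard models of disordered statistical mechanics. A $d$-dimensional surface in $(d+n)$-dimensional space is described by its heights $\vp_x\in\R^n$ over the sites $x$ of a box of side $L$ in $\Z^d$, with zero boundary values. Its energy is
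\begin{equation}\label{eq:energy-intro}
A(\vp)=\frac12\sum_{x\sim y}|\vp_x-\vp_y|^2+\sum_x F_x(\vp_x),
\end{equation}
where the $F_x$ are independent random potentials. The first term keeps the surface flat, and the second one makes it wander in search of low potential. The basic question is how high the surface is, either in the ground state or under the Gibbs measure.

For $d=1$, \eqref{eq:energy-intro} is the action of a directed polymer. For $d\ge2$ and $n=1$, it models domain walls in disordered magnets. Short-range correlations of $F_x(\cdot)$ correspond to random bonds~\cite{HH}, and Brownian $F_x(\cdot)$ corresponds to a random field~\cite{GM,Villain}.

The special role of $d=4$ was recognized by Larkin~\cite{Larkin}, who replaced the potentials by random linear functions. In that model the height is of order $L^{(4-d)/2}$ for $d<4$, of order $(\log L)^{1/2}$ for $d=4$, and bounded for $d>4$; see~\cite{DHP} for a mathematical treatment. Nonlinear potentials create many competing minima and are expected to give smaller heights. Fisher's functional renormalization group~\cite{Fisher} predicts a height $L^{\xi}$ with $\xi\sim\xi_1(4-d)$ as $d\uparrow4$. In dimension four, the power law is expected to turn into
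\begin{equation}\label{eq:prediction}
(\log L)^{\xi_1},
\end{equation}
see~\cite{EN} and the discussion in~\cite{DEHP}. For $n=1$, the predicted values are $\xi_1=1/3$ for a random field and $\xi_1=0.2083\ldots$ for random bonds. For fractional Brownian potentials with Hurst index $H$, the predicted value is $\xi_1=1/(4-2H)$.

Ground states of~\eqref{eq:energy-intro} in general dimension were studied rigorously by Dembin, Elboim, Hadas, and Peled~\cite{DEHP}. For short-range potentials they proved $\frac{4-d}{4+n}\le\xi\le\frac{4-d}4$ for $d\le3$, and localization for $d\ge5$. For $d=4$, they showed that a positive fraction of the heights are at least of order $(\log\log L)^{1/(4+n)}$, and that the mean absolute height is $O(\log L)$.

Dembin, Elboim, and Peled~\cite{DEP} treated fractional Brownian potentials and found the exact exponent $\xi=\frac{4-d}{4-2H}$ for $d\le3$. For $d=4$, their lower bound is again a power of $\log\log L$ and their upper bound is a power of $\log L$. To our knowledge, the order of the height in the critical dimension has not been determined for any of these potentials.

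Our main goal is to prove~\eqref{eq:prediction} for fractional Brownian potentials, up to constant factors, for all $H$, all $n$, and all temperatures. For short-range potentials, we obtain the bounds $\frac1{4+n}$ and $\frac14$ on the exponent of $\log L$. They are the critical counterparts of the bounds of~\cite{DEHP} on $\xi/(4-d)$. The exact short-range exponent remains open.

Let us describe the difficulty informally. For $d<4$, the height comes from the largest length scale. For $d=4$, each of the $\log L$ dyadic scales makes a contribution $h_j^2$ to its variance. If the potential has finite variance, concentration of the energy gives $h_j=O(1)$ for each scale separately, and this cannot lead beyond Larkin's $(\log L)^{1/2}$. One has to show that the scales compete for the same disorder. Our central estimate, Theorem~\ref{thm:HS}, is a rigorous form of the statement $\sum_jh_j^4=O(1)$. By the Cauchy--Schwarz inequality, that statement gives $\sum_jh_j^2=O(\sqrt{\log L})$.

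We start from the idea behind the work of Bakhtin and Li~\cite{BL} on polymers and the Burgers equation. A shear of space-time preserves the law of the potential and changes the quadratic action by an explicit amount. They deduce that the shape function is exactly quadratic, and that polymer measures with a given slope are unique. For surfaces, every deterministic displacement $\vp\mapsto\vp+s$ is such a shear. This is the statistical tilt symmetry of~\cite{SVBO}, which is also the main tool in~\cite{DEHP,DEP}.

We shear by the surface itself. In the resulting frame, the potential, the elastic force, and the elastic matrix all enter the energy of a competing surface linearly. Pr\'ekopa's theorem~\cite{Prekopa} then makes the averaged weight log-concave in all three. Its total mass is a determinant, which is known exactly. The decisive step is to vary the elastic matrix: the curvature of $\log\det$ bounds the response of the potential energy, and hence the covariance of the surface.

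Several ingredients have antecedents. For a single site and a Brownian potential, log-concavity of the law of the minimizer is a theorem of Balabdaoui and Wellner~\cite{BW}. Lemma~\ref{lem:smooth} is an inequality of Brascamp--Lieb type~\cite{BrL}. Our lower bounds use projection onto linear functions of the disorder, a classical device going back at least to~\cite{WA}.

We describe the model in Section~\ref{sec:setting} and state the results in Section~\ref{sec:results}. Sections~\ref{sec:shear} and~\ref{sec:logconcave} develop the consequences of shear invariance. The upper and lower bounds for a general elastic matrix are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and Section~\ref{sec:four} completes the proofs of the main theorems. Two auxiliary lemmas are proved in Section~\ref{sec:aux}.

\section{The setting. Gaussian potentials}\label{sec:setting}

Most of our reasoning does not use the geometry of the lattice. So let $\Lambda$ be a finite set, let $Q$ be a symmetric positive definite matrix indexed by $\Lambda$, and let $G=Q^{-1}$. For $\vp\in(\R^n)^\Lambda$, we define
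\[
A(\vp)=\frac12\sum_{x,y\in\Lambda}Q(x,y)\,\vp_x\cdot\vp_y+\sum_{x\in\Lambda}F_x(\vp_x).
\]
The main example is $\Lambda=\Lambda_L=\{-L,\dots,L\}^4$ with $Q$ equal to minus the lattice Laplacian with zero boundary values. It gives~\eqref{eq:energy-intro} with $d=4$, and we call it \emph{the four-dimensional model}.

\subsection{The requirements on the random potential}
We make two standing assumptions.
\begin{description}
\item[(A1)] The fields $F_x$, $x\in\Lambda$, are independent copies of a random field $F$ on $\R^n$.
\item[(A2)] $F$ is a centered Gaussian field with continuous realizations and
\[
F(t)=\int_{\R^n}(e^{ik\cdot t}-1)\,W(dk).
\]
Here $W$ is a Hermitian Gaussian noise with $\E|W(dk)|^2=\nu(dk)$, and $\nu$ is a symmetric measure on $\R^n\setminus\{0\}$ with $\int\min(1,|k|^2)\,\nu(dk)<\infty$.
\end{description}
Thus $F$ has stationary increments. Stationary fields are covered too, since subtracting $F(0)$ does not affect the surface.

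For $u>0$, we split $F=F^<+F^>-F^>(0)$ into the independent parts
\[
F^<(t)=\int_{|k|\le1/u}(e^{ik\cdot t}-1)\,W(dk),\qquad F^>(t)=\int_{|k|>1/u}e^{ik\cdot t}\,W(dk).
\]
The field $F^<$ is smooth, and $F^>$ is continuous and stationary. We measure their sizes by
\[
\Delta(u)=\E|\nabla F^<(0)|^2=\int_{|k|\le 1/u}|k|^2\nu(dk),\qquad
\sigma^2(u)=\E F^>(0)^2=\nu\{|k|>1/u\}.
\]

Two classes of potentials are of special interest.
\begin{description}
\item[(F)] \emph{Fractional Brownian potentials.} Here $\E(F(t)-F(t'))^2=\lambda^2|t-t'|^{2H}$ with $\lambda>0$ and $H\in(0,1)$. The measure $\nu$ is a multiple of $|k|^{-n-2H}dk$.
\item[(S)] \emph{Short-range potentials.} Here $\nu$ is finite, and near the origin it dominates a positive multiple of the Lebesgue measure.
\end{description}
Class (S) contains the smoothed white noise of~\cite{DEHP}. For that potential, $\nu$ is a multiple of $|\hat b(k)|^2dk$, where $b\ge0$ is a Lipschitz bump function.

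In both classes, there are constants $c,C>0$ such that
\begin{equation}\label{eq:spectral}
c\,u^{2\gamma_--2}\le\Delta(u)\le C\,u^{2\gamma_+-2},\qquad \sigma^2(u)\le C\,u^{2\gamma_+},\qquad u\ge1.
\end{equation}
In case (F) we have $\gamma_-=\gamma_+=H$. In case (S) we have $\gamma_-=-n/2$ and $\gamma_+=0$.

\subsection{Gibbs measures and ground states}
We call a random field $V$ on a Euclidean space \emph{admissible} if it is centered, Gaussian, continuous, has stationary increments, and satisfies $\E V(z)^2=o(|z|^2)$ as $z\to\infty$. The field $F$ is admissible, by dominated convergence in the bound $\E F(t)^2\le\int\min(4,|k|^2|t|^2)\,\nu(dk)$. So are $F^<$, $F^>$, the derivatives of $F^<$, and $\vp\mapsto\sum_xF_x(\vp_x)$.

\begin{lemma}\label{lem:growth}
If $V$ is admissible and $\eps>0$, then $\sup_z\big(|V(z)|-\eps|z|^2\big)$ has finite exponential moments of all orders.
\end{lemma}

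For a temperature $T>0$, the Gibbs measure has density $Z^{-1}e^{-A(\vp)/T}$, and the free energy is $\Fc=-T\log Z$. Lemma~\ref{lem:growth} shows that $Z$, $Z^{-1}$, and all Gibbs averages used below are dominated by random variables with finite moments of all orders. The domination is locally uniform in all parameters. So at $T>0$ we may differentiate under the expectation, and we do so without further comment.

For $T=0$, we let $\vp$ be the minimizer of $A$, and we set $\Fc=\min A$.

\begin{lemma}\label{lem:zero}
With probability one, $A$ has a unique minimizer, and the Gibbs measure converges weakly to the point mass at this minimizer as $T\downarrow0$. The free energy converges to $\min A$ in $L^2$.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:aux}. From now on, $\Pp$ and $\E$ refer to the joint law of the potential and the surface, and $\langle\cdot\rangle$ denotes the Gibbs average in a given potential. We write
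\[
m_x=\E|\vp_x|^2,\qquad x\in\Lambda.
\]

\section{Main results}\label{sec:results}

In the first two theorems, $x_L$ is a uniformly distributed site of $\Lambda_L$, independent of everything else. The constants may depend on $n$, $\nu$, and $T$, but not on $L$.

\begin{theorem}\label{thm:fbm}
Consider the four-dimensional model with a potential of class {\rm(F)}, any $n\in\N$, and any $T\ge0$. Let $h_L=(\log L)^{1/(4-2H)}$.
\begin{enumerate}[1.]
\item There is $C$ such that $\E|\vp_{x_L}|^2\le Ch_L^2$ for all $L\ge2$.
\item For every $\eps>0$, there is $c>0$ such that $\Pp\{|\vp_{x_L}|\ge ch_L\}\ge1-\eps$ for all large $L$.
\item There are $c,C>0$ such that $cL^4h_L^{2H}\le\Var\Fc\le CL^4h_L^{2H}$ for all large $L$.
\end{enumerate}
\end{theorem}

In particular, both $|\vp_{x_L}|/h_L$ and its reciprocal are tight. The mean squared height $|\Lambda_L|^{-1}\sum_xm_x$ is of order $(\log L)^{1/(2-H)}$.

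\begin{theorem}\label{thm:short}
Consider the four-dimensional model with a potential of class {\rm(S)}, any $n\in\N$, and any $T\ge0$.
\begin{enumerate}[1.]
\item There is $C$ such that $\E|\vp_{x_L}|^2\le C(\log L)^{1/2}$ for all $L\ge2$.
\item For every $\eps>0$, there is $c>0$ such that
\[
\Pp\big\{|\vp_{x_L}|\ge c(\log L)^{1/(4+n)}\big\}\ge1-\eps
\]
for all large $L$.
\end{enumerate}
\end{theorem}

So the height is polylogarithmic, and its exponent is at most half of Larkin's.

\begin{remark}\rm
In a box, these statements concern a typical site, and we do not prove them for a prescribed site. One can also take $\Lambda$ to be the discrete four-dimensional torus of side $L$, and $Q$ to be minus the Laplacian plus $L^{-2}$ times the identity. The proofs apply without change. By translation invariance, both theorems then hold at every site.
\end{remark}

Both theorems follow from a pair of inequalities valid for every elastic matrix.

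\begin{theorem}\label{thm:general}
Assume {\rm(A1)} and {\rm(A2)}, and let $T\ge0$. Then the law of $\vp$ under $\Pp$ is symmetric and log-concave. For every $u>0$,
\begin{equation}\label{eq:upper}
\sum_{y\in\Lambda}m_y\le nT\tr G+\Delta(u)\tr G^2+2\sigma(u)\sqrt{n|\Lambda|\tr G^2},
\end{equation}
and for every $u>0$ and $y\in\Lambda$,
\begin{equation}\label{eq:lower}
m_y\ge\Delta(u)\sum_{x\in\Lambda}G(x,y)^2\Big(1-\frac{m_x}{2u^2}\Big)_+^2.
\end{equation}
\end{theorem}

These inequalities express the following picture. If the surface has height $u$, then the wavelengths of the potential longer than $u$ act on it as a Larkin force with variance $\Delta(u)$. The shorter wavelengths contribute at most the last term of~\eqref{eq:upper}. For fractional Brownian potentials, the two contributions have the same order at the self-consistent value of $u$.

\section{Shear invariance}\label{sec:shear}

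In Sections~\ref{sec:shear}--\ref{sec:lower} we assume $T>0$. It is convenient to work with an admissible field $V$ on $\R^D$, a symmetric positive definite $D\times D$ matrix $K$, and the Gibbs measure with density proportional to
\[
\exp\Big(-V(\vp)-\frac12\vp\cdot K\vp\Big).
\]
Our model corresponds to
\begin{equation}\label{eq:dictionary}
D=n|\Lambda|,\qquad K=\frac{Q\otimes I_n}{T},\qquad V(\vp)=\frac1T\sum_xF_x(\vp_x).
\end{equation}
We write $\E_K$ when the dependence on $K$ matters. The field $V(\cdot)-V(0)$ has the same law as its reflection in the origin. Hence the law of $\vp$ is symmetric, and $\E\vp=0$.

We say that a continuous centered field $\zeta$ on $\R^D$ is a \emph{companion} of $V$ if the two fields are jointly Gaussian and the law of the pair
\[
\big(V(s+\cdot)-V(s),\ \zeta(s+\cdot)\big)
\]
does not depend on $s\in\R^D$. We also define
\begin{equation}\label{eq:Theta}
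\Theta(V,p,K)=\int_{\R^D}\exp\Big(V(0)-V(z)-p\cdot z-\frac12z\cdot Kz\Big)dz,\qquad p\in\R^D.
\end{equation}
The first lemma describes the system as seen from the surface.

\begin{lemma}\label{lem:palm}
Let $\zeta$ be a companion of $V$. For every measurable $f\ge0$,
\[
\E_Kf(\vp,\zeta(\vp))=\int_{\R^D}\E\,\frac{f(s,\zeta(0))}{\Theta(V,Ks,K)}\,ds.
\]
\end{lemma}

\begin{proof}
Fix $s$, and substitute $\vp=s+z$ in the partition function. We see that the Gibbs density at $s$ equals $1/\Theta(V(s+\cdot)-V(s),Ks,K)$. By Fubini's theorem, the left-hand side is
\[
\int_{\R^D}\E\,\frac{f(s,\zeta(s))}{\Theta(V(s+\cdot)-V(s),Ks,K)}\,ds.
\]
For each $s$, the definition of a companion allows us to remove the shift by $s$ from both fields.
\end{proof}

The second lemma says that the mean linear response does not depend on the disorder. It goes back to~\cite{SVBO}, and it plays the part of the quadratic shape function of~\cite{BL}.

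\begin{lemma}\label{lem:response}
If $f\in C^1(\R^D)$ has a polynomially bounded gradient, then
\[
\E\big[\langle\vp f\rangle-\langle\vp\rangle\langle f\rangle\big]=K^{-1}\,\E\nabla f(\vp).
\]
In particular, $\E\,\vp\otimes\vp=K^{-1}+\E\,\langle\vp\rangle\otimes\langle\vp\rangle$.
\end{lemma}

\begin{proof}
For $h\in\R^D$, let $\langle\cdot\rangle^h$ be the Gibbs average with the extra weight $e^{h\cdot\vp}$. The substitution $\vp=\vp'+K^{-1}h$ removes this weight and replaces $V$ by $V(K^{-1}h+\cdot)$. The increments of the latter field have the same law as those of $V$. Therefore,
\[
\E\langle f\rangle^h=\E f(\vp+K^{-1}h).
\]
We differentiate this at $h=0$. The last claim follows by taking coordinate functions for $f$.
\end{proof}

\section{Log-concavity}\label{sec:logconcave}

We will use Pr\'ekopa's theorem~\cite{Prekopa} in the following form. If $f(a,b)$ is log-concave on $\mathcal C\times\R^N$, where $\mathcal C$ is a convex subset of a Euclidean space, then $a\mapsto\int f(a,b)\,db$ is log-concave on $\mathcal C$.

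\begin{theorem}\label{thm:concave}
The law of $\vp$ is log-concave. If $\zeta$ is a companion of $V$ and $\sigma^2=\E\zeta(0)^2$, then
\[
\Phi(t,K)=\log\E_Ke^{t\zeta(\vp)}-\frac{t^2\sigma^2}{2}+\log\det K
\]
is jointly concave in $t\in\R$ and the positive definite matrix $K$.
\end{theorem}

\begin{proof}
Let $R(z)=\E[\zeta(0)V(z)]$ and
\[
\Psi(t,p,K)=\E\,\frac1{\Theta(V+tR,p,K)}.
\]
We first show that $\Psi$ is log-concave in $(t,p,K)$.

Choose an orthonormal basis $(g_j)$ of the Gaussian Hilbert space generated by $V$, and expand $V(z)-V(0)=\sum_jg_jv_j(z)$. Let $V_N$ be the sum of the first $N$ terms. For each $z$, the exponent in the integral defining $\Theta(V_N+tR,p,K)$ is a linear function of $(g_1,\dots,g_N,t,p,K)$. By H\"older's inequality, $\log\Theta(V_N+tR,p,K)$ is jointly convex in these variables. Since the Gaussian density is log-concave, Pr\'ekopa's theorem shows that
\[
\Psi_N(t,p,K)=\E\,\frac1{\Theta(V_N+tR,p,K)}
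\]
is log-concave.

Now fix $(t,p,K)$. For each $z$, the variables $e^{-V_N(z)}$ converge to $e^{V(0)-V(z)}$ in $L^1$. Their expectations are at most $e^{\Var(V(z)-V(0))/2}=e^{o(|z|^2)}$. Dominated convergence in $z$ gives $\Theta(V_N+tR,p,K)\to\Theta(V+tR,p,K)$ in $L^1$.

Restricting the integral~\eqref{eq:Theta} to the unit cube and using Jensen's inequality, we also get
\[
\frac1{\Theta(V_N+tR,p,K)}\le C\exp\Big(\int_{[0,1]^D}V_N(z)\,dz\Big),
\]
with $C$ independent of $N$. The right-hand side is bounded in $L^2$. So $\Psi_N\to\Psi$ pointwise, and $\Psi$ is log-concave.

By Lemma~\ref{lem:palm}, the law of $\vp$ has density $s\mapsto\Psi(0,Ks,K)$, which proves the first claim. Next, the Cameron--Martin formula says that tilting by $e^{t\zeta(0)-t^2\sigma^2/2}$ shifts $V$ by $tR$. So Lemma~\ref{lem:palm} and the substitution $p=Ks$ give
\[
\E_Ke^{t\zeta(\vp)}=e^{t^2\sigma^2/2}\int_{\R^D}\Psi(t,Ks,K)\,ds=\frac{e^{t^2\sigma^2/2}}{\det K}\int_{\R^D}\Psi(t,p,K)\,dp.
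\]
In other words, $e^{\Phi(t,K)}=\int\Psi(t,p,K)\,dp$. A second application of Pr\'ekopa's theorem completes the proof.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section we prove~\eqref{eq:upper}. We treat the short and the long wavelengths of the potential separately.

\subsection{Comparison of covariances}
The next theorem bounds the effect of adding a stationary field to the potential. Only the variance of that field enters the estimate. We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\begin{theorem}\label{thm:HS}
Let $V_0$ be admissible. Let $V_1$ be an independent, continuous, stationary, centered Gaussian field with variance $\sigma^2$. Denote by $M_\beta$ the matrix $\E_K\,\vp\otimes\vp$ for the potential $V_0+\beta V_1$. Then
\[
\big\|K^{1/2}(M_1-M_0)K^{1/2}\big\|_{\HS}\le2\sigma.
\]
\end{theorem}

\begin{proof}
For the potential $V_0+\beta V_1$, let
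\[
f(\beta,K)=-\E\log\int e^{-V_0(\vp)-\beta V_1(\vp)-\frac12\vp\cdot K\vp}\,d\vp,\qquad a(\beta,K)=\E_KV_1(\vp).
\]
Fix a symmetric matrix $S$, and let $K_\eps=K^{1/2}(I+\eps S)K^{1/2}$ for small $|\eps|$. Then
\begin{equation}\label{eq:derivatives}
\partial_\beta f=a,\qquad \frac{d}{d\eps}f(\beta,K_\eps)\Big|_{\eps=0}=\frac12\tr\big(SK^{1/2}M_\beta K^{1/2}\big).
\end{equation}

For each $\beta$, the field $V_1$ is a companion of $V_0+\beta V_1$. Since $K=(K_\eps+K_{-\eps})/2$, Theorem~\ref{thm:concave} gives
\[
\Phi(t,K_\eps)+\Phi(-t,K_{-\eps})\le2\Phi(0,K)=2\log\det K,\qquad t\in\R.
\]
By Jensen's inequality,
\[
\Phi(\pm t,K_{\pm\eps})\ge\pm t\,a(\beta,K_{\pm\eps})-\frac{t^2\sigma^2}2+\log\det K+\log\det(I\pm\eps S).
\]
Combining these two estimates, we obtain
\[
t\big(a(\beta,K_\eps)-a(\beta,K_{-\eps})\big)\le t^2\sigma^2-\log\det(I-\eps^2S^2),\qquad t\in\R.
\]
Optimization in $t$ gives
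\[
\big|a(\beta,K_\eps)-a(\beta,K_{-\eps})\big|\le2\sigma\sqrt{-\log\det(I-\eps^2S^2)}.
\]
We integrate over $\beta\in[0,1]$ and use the first identity in~\eqref{eq:derivatives}:
\[
\big|f(1,K_\eps)-f(1,K_{-\eps})-f(0,K_\eps)+f(0,K_{-\eps})\big|\le2\sigma\sqrt{-\log\det(I-\eps^2S^2)}.
\]
Now we divide by $\eps$ and let $\eps\downarrow0$. The second identity in~\eqref{eq:derivatives} yields
\[
\big|\tr\big(SK^{1/2}(M_1-M_0)K^{1/2}\big)\big|\le2\sigma\|S\|_{\HS}.
\]
Since $S$ is an arbitrary symmetric matrix, the theorem follows.
\end{proof}

\subsection{Smooth potentials}
For the long wavelengths, we show that the linear model of Larkin is the worst case.

\begin{lemma}\label{lem:smooth}
In the model where every $F_x$ is replaced by $F_x^<$,
\[
\E|\vp_y|^2\le nTG(y,y)+\Delta(u)\sum_xG(x,y)^2,\qquad y\in\Lambda.
\]
\end{lemma}

\begin{proof}
Fix a coordinate $i\in\{1,\dots,n\}$, and set
\begin{equation}\label{eq:delta-i}
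\delta_i=\E\big(\partial_iF^<(0)\big)^2=\int_{|k|\le1/u}k_i^2\,\nu(dk),
\end{equation}
so that $\sum_i\delta_i=\Delta(u)$. The field
\[
\zeta(\vp)=\sum_xG(y,x)\,\partial_iF_x^<(\vp_x)
\]
is a directional derivative of the potential, hence a companion. Its variance at a fixed point is $\delta_i\sum_xG(x,y)^2$.

Integration by parts in $\vp$ gives $\langle\nabla A\rangle=0$. Multiplying this identity by $G$, we get $\langle\vp^i_y\rangle=-\langle\zeta(\vp)\rangle$. In particular, $\E\zeta(\vp)=0$. Theorem~\ref{thm:concave} gives $\partial_t^2\Phi(0,K)\le0$, which means that $\Var\zeta(\vp)\le\E\zeta(0)^2$. Therefore,
\[
\E\langle\vp_y^i\rangle^2\le\E\zeta(\vp)^2\le\delta_i\sum_xG(x,y)^2.
\]
By Lemma~\ref{lem:response} and~\eqref{eq:dictionary}, $\E(\vp_y^i)^2=TG(y,y)+\E\langle\vp_y^i\rangle^2$. It remains to sum over $i$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:upper} for $T>0$]
We apply Theorem~\ref{thm:HS} with $K$ from~\eqref{eq:dictionary} and
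\[
V_0(\vp)=\frac1T\sum_xF^<_x(\vp_x),\qquad V_1(\vp)=\frac1T\sum_xF_x^>(\vp_x).
\]
The potential $V_0+V_1$ differs from that of our model by a random constant, so $\tr M_1=\sum_ym_y$. The variance of $V_1$ is $|\Lambda|\sigma^2(u)/T^2$, and $\|K^{-1}\|_{\HS}=T\sqrt{n\tr G^2}$. By the Cauchy--Schwarz inequality,
\[
\tr(M_1-M_0)\le\|K^{-1}\|_{\HS}\big\|K^{1/2}(M_1-M_0)K^{1/2}\big\|_{\HS}\le2\sigma(u)\sqrt{n|\Lambda|\tr G^2}.
\]
Lemma~\ref{lem:smooth} gives $\tr M_0\le nT\tr G+\Delta(u)\tr G^2$, and~\eqref{eq:upper} follows.
\end{proof}

\section{The lower bound}\label{sec:lower}

Here we project the mean height onto the long-wavelength forces. The law of the surface enters the projection only through the second moments $m_x$.

\begin{proof}[Proof of~\eqref{eq:lower} for $T>0$]
Fix a coordinate $i$. The Gaussian variables $\eta_x=\partial_iF_x^<(0)$, $x\in\Lambda$, are independent, with variance $\delta_i$ given by~\eqref{eq:delta-i}. The variable $\eta_x$ is independent of the potentials at the other sites, and
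\[
\psi(t):=\E[\eta_xF_x(t)]=\int_{|k|\le1/u}k_i\sin(k\cdot t)\,\nu(dk).
\]
Since $\cos\theta\ge1-\theta^2/2$, we have
\begin{equation}\label{eq:psi}
\partial_i\psi(t)=\int_{|k|\le1/u}k_i^2\cos(k\cdot t)\,\nu(dk)\ge\delta_i\Big(1-\frac{|t|^2}{2u^2}\Big),\qquad t\in\R^n.
\end{equation}

We use Gaussian integration by parts and then Lemma~\ref{lem:response}, with $K^{-1}=T\,G\otimes I_n$:
\[
\E\big[\eta_x\langle\vp_y^i\rangle\big]
=-\frac1T\,\E\big[\langle\vp_y^i\,\psi(\vp_x)\rangle-\langle\vp^i_y\rangle\langle\psi(\vp_x)\rangle\big]
=-G(y,x)\,\E\,\partial_i\psi(\vp_x).
\]
By~\eqref{eq:psi}, the absolute value of this expression is at least
\[
\delta_i\,|G(x,y)|\Big(1-\frac{m_x}{2u^2}\Big)_+.
\]
If $\delta_i>0$, Bessel's inequality for the orthonormal system $(\eta_x/\sqrt{\delta_i})_{x\in\Lambda}$ gives
\[
\E(\vp_y^i)^2\ge\E\langle\vp^i_y\rangle^2\ge\delta_i\sum_xG(x,y)^2\Big(1-\frac{m_x}{2u^2}\Big)_+^2.
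\]
For $\delta_i=0$ this is trivial. Summation over $i$ gives~\eqref{eq:lower}.
\end{proof}

\section{Zero temperature and dimension four}\label{sec:four}

We need three standard facts on log-concave probability measures. They form a class closed under linear maps and weak limits~\cite{Borell}. Their fourth moments are bounded by a constant times the squares of their second moments~\cite{Borell}. On the line, a log-concave law with variance $v>0$ has a density bounded by $v^{-1/2}$, see~\cite[Lemma~5.5]{LV}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $T>0$, all the claims have been proved in Sections~\ref{sec:shear}--\ref{sec:lower}. By Lemma~\ref{lem:zero}, the law of $\vp$ converges weakly to the law of the ground state as $T\downarrow0$. So the latter is symmetric and log-concave.

By~\eqref{eq:upper}, the second moments are bounded uniformly in $T\in(0,1]$, and then so are the fourth moments. Hence each $m_x$ converges to its value at $T=0$. Both inequalities pass to the limit.
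\end{proof}

We turn to the four-dimensional model. Its Green function satisfies
\begin{equation}\label{eq:green-upper}
0\le G(x,y)\le C(1+|x-y|)^{-2},
\end{equation}
because the Green function of $\Z^4$ is of order $(1+|x-y|)^{-2}$, see~\cite[Chapter~4]{LL}.

Suppose that $x$ and $y$ are at distance at least $L^{3/4}$ from the complement of $\Lambda_L$. By the maximum principle, the two Green functions then differ by $O(L^{-3/2})$. So, for large $L$ and such $x,y$,
\begin{equation}\label{eq:green-lower}
G(x,y)\ge c(1+|x-y|)^{-2}\qquad\text{if }|x-y|\le2\sqrt L.
\end{equation}

The next lemma says that every set of positive density sees all the scales.

\begin{lemma}\label{lem:density}
There is $c>0$ with the following property. For every $\eps>0$, all sufficiently large $L$, and every $B\subset\Lambda_L$ with $|B|\ge\eps|\Lambda_L|$,
\[
\sum_{x,y\in B}G(x,y)^2\ge c\,\eps^2|\Lambda_L|\log L.
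\]
\end{lemma}

\begin{proof}
Discard the points of $B$ lying within distance $L^{3/4}$ of the complement of $\Lambda_L$. For large $L$, the remaining set $B'$ has at least $\eps|\Lambda_L|/2$ points.

For each $r\in\{1,2,4,\dots\}$ with $r\le\sqrt L$, partition $\Z^4$ into cubes of side $r$. At most $C|\Lambda_L|r^{-4}$ of them meet $\Lambda_L$. Let $N_r$ be the number of ordered pairs of points of $B'$ lying in a common cube. By the Cauchy--Schwarz inequality, $N_r\ge c\,\eps^2|\Lambda_L|r^4$.

For a given pair $x,y$, the sum of $r^{-4}$ over those $r$ for which they share a cube is at most $C(1+|x-y|)^{-4}$. This sum is empty unless $|x-y|\le2\sqrt L$. So~\eqref{eq:green-lower} gives
\[
\sum_{x,y\in B'}G(x,y)^2\ge c\sum_rr^{-4}N_r\ge c\,\eps^2|\Lambda_L|\log L. \qedhere
\]
\end{proof}

\begin{proof}[Proof of parts 1 and 2 of Theorems~\ref{thm:fbm} and~\ref{thm:short}]
We use only~\eqref{eq:spectral}, so the two cases can be treated together. It suffices to consider large $L$.

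By~\eqref{eq:green-upper}, we have $\tr G\le C|\Lambda_L|$ and $\tr G^2\le C|\Lambda_L|\log L$. Dividing~\eqref{eq:upper} by $|\Lambda_L|$, we get
\[
\E|\vp_{x_L}|^2\le C\big(1+u^{2\gamma_+-2}\log L+u^{\gamma_+}\sqrt{\log L}\big),\qquad u\ge1.
\]
For $u=(\log L)^{1/(4-2\gamma_+)}$, each of the last two terms in the parentheses equals $u^2$. This proves part~1.

For part~2, let $u\ge1$ and $B=\{x\in\Lambda_L:m_x\le u^2\}$. By~\eqref{eq:lower},
\[
u^2\ge m_y\ge\frac{\Delta(u)}4\sum_{x\in B}G(x,y)^2,\qquad y\in B.
\]
Suppose that $|B|\ge\eps|\Lambda_L|/2$. We sum the last inequality over $y\in B$ and use Lemma~\ref{lem:density} and~\eqref{eq:spectral}. This gives
\[
u^{4-2\gamma_-}\ge c\,\eps^2\log L.
\]
This inequality fails for $u=c_\eps(\log L)^{1/(4-2\gamma_-)}$ if $c_\eps>0$ is small enough, and this $u$ is at least $1$ for large $L$. So with this choice of $u$, we have $|B|<\eps|\Lambda_L|/2$.

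If $x\notin B$, then some coordinate of $\vp_x$ has variance at least $u^2/n$. Its law is log-concave, so its density is at most $\sqrt n/u$. Hence $\Pp\{|\vp_x|<\theta u\}\le2\theta\sqrt n$ for every $\theta>0$. Taking $\theta=\eps/(4\sqrt n)$, we obtain $\Pp\{|\vp_{x_L}|<\theta u\}\le\eps$.
\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{thm:fbm}]
Let us first assume $T>0$. The Gaussian Poincar\'e inequality and Jensen's inequality give
\begin{equation}\label{eq:var-upper}
\Var\Fc\le\lambda^2\sum_x\E|\vp_x|^{2H}.
\end{equation}
For the opposite bound, we use the independent variables $\eta_x=-F_x^>(0)$. They have variance $\sigma^2(u)$, and
\[
\chi_u(t):=\E[\eta_xF_x(t)]=\int_{|k|>1/u}\big(1-\cos(k\cdot t)\big)\,\nu(dk)\ge0.
\]
Gaussian integration by parts gives $\E[\eta_x\Fc]=\E\chi_u(\vp_x)$. So, by Bessel's inequality,
\begin{equation}\label{eq:var-lower}
\Var\Fc\ge\sigma^{-2}(u)\sum_x\big(\E\chi_u(\vp_x)\big)^2.
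\end{equation}
Both inequalities extend to $T=0$, by Lemma~\ref{lem:zero} and the uniform moment bounds in the proof of Theorem~\ref{thm:general}.

By part~1 and Jensen's inequality, the right-hand side of~\eqref{eq:var-upper} is at most $CL^4h_L^{2H}$.

To bound the right-hand side of~\eqref{eq:var-lower}, we note that $\chi_u(t)=u^{2H}\chi_1(t/u)$ and $\sigma^2(u)=u^{2H}\sigma^2(1)$ by scaling. The function $\chi_1$ is continuous and positive away from the origin. By the Riemann--Lebesgue lemma, it tends to $\sigma^2(1)>0$ at infinity. So $\chi_u(t)\ge cu^{2H}$ for $|t|\ge u$, and
\[
\Var\Fc\ge c\,u^{2H}\sum_x\Pp\{|\vp_x|\ge u\}^2\ge c\,u^{2H}|\Lambda_L|\,\Pp\{|\vp_{x_L}|\ge u\}^2.
\]
By part~2, the last probability is at least $1/2$ when $u$ is a small constant times $h_L$.
\end{proof}

\section{Proofs of the lemmas from Section~\ref{sec:setting}}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
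Let $V$ be defined on $\R^D$. For $j\in\Z^D$, let $\omega_j$ be the supremum of $|V(j+z)-V(j)|$ over $z\in[0,1]^D$. These variables have a common law. By Fernique's theorem, it has finite exponential moments of all orders.

On the cube $j+[0,1]^D$, we have $|z|^2\ge|j|^2/2-D$. So, for $p>0$, the Cauchy--Schwarz inequality gives
\begin{align*}
\E\exp\Big(p\sup_z\big(|V(z)|-\eps|z|^2\big)\Big)
&\le C\sum_{j\in\Z^D}e^{-p\eps|j|^2/2}\,\E e^{p|V(j)|+p\omega_j}\\
&\le C'\sum_{j\in\Z^D}e^{-p\eps|j|^2/2+p^2\E V(j)^2}.
\end{align*}
The series converges because $\E V(j)^2=o(|j|^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zero}]
By Lemma~\ref{lem:growth}, there are a constant $a>0$ and a random variable $\rho\ge0$ with finite moments of all orders such that
\begin{equation}\label{eq:coercive}
a|\vp|^2-\rho\le A(\vp)\le a^{-1}|\vp|^2+\rho.
\end{equation}
So minimizers exist.

For uniqueness, we adapt the argument that excludes exceptional slopes in~\cite{BL}. The function $h\mapsto\min_\vp(A(\vp)-h\cdot\vp)$ is finite and concave, hence differentiable for almost every $h$. If $\vp$ is a minimizer for $h$, then $-\vp$ is a supergradient at $h$. So the minimizer is unique at every point of differentiability. By Fubini's theorem, for almost every $h$ it is unique with probability one. The shear $\vp\mapsto\vp+(G\otimes I_n)h$ shows that the probability of uniqueness does not depend on $h$. Hence it equals $1$ at $h=0$.

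Since $A$ is continuous, satisfies~\eqref{eq:coercive}, and has a unique minimizer, Laplace's method gives the almost sure convergence of the Gibbs measure and of the free energy. Finally, \eqref{eq:coercive} implies $|\Fc|\le C+\rho$ for all $T\in(0,1]$. So the free energy also converges in $L^2$.
\end{proof}

\end{document}
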